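\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bd}{\mathbf d}
\newcommand{\bi}{\boldsymbol\iota}
\newcommand{\bL}{\mathbf L}
\newcommand{\tF}{\widetilde F}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\ch}{\operatorname{ch}}

\theoremstyle{definition}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{propo}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{re}[teo]{Remark}

\begin{document}

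\title[$L$-classes of complex analytic spaces]{The Brasselet-Sch\"urmann-Yokura conjecture on $L$-classes of complex analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brasselet-Sch\"urmann-Yokura conjecture identifies the Goresky-MacPherson $L$-class of a compact complex algebraic variety with a Hodge-theoretic Hirzebruch class. It was proved for rational homology manifolds by Fern\'andez de Bobadilla, Pallar\'es and Saito, and recently for all compact varieties by Tan. We prove it for every pure-dimensional complex analytic space, with coefficients in any polarizable Hodge module. The space need not be algebraic, K\"ahler or compact. In degree zero we obtain a Hodge index theorem for all compact complex spaces. The main step is a signature formula for an arbitrary flat Hermitian bundle on the complement of a normal crossing configuration in a smooth manifold. We prove it by realizing intersection cohomology as the kernel of a bounded perturbation of a sum of signature operators.
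\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hodge index theorem, from manifolds to singular spaces}
For a compact K\"ahler manifold $X$, the Hodge-Riemann relations give the following expression for the signature:
\begin{equation}\label{eq:classical}
\sigma(X)=\sum_p\chi(X,\Omega^p_X).
\end{equation}
In F. Hirzebruch's theory \cite{Hi}, this reflects the fact that the characteristic class $T_y^*(TX)$ becomes the $L$-class at $y=1$. By the index theorem of M. Atiyah and I. Singer \cite{AS}, formula (\ref{eq:classical}) holds on every compact complex manifold, including those with no Hodge decomposition.

Both classes have counterparts on singular spaces. M. Goresky and R. MacPherson \cite{GM1} obtained a homology class $L_*(X)$ from signatures in intersection cohomology, and S. Cappell and J. Shaneson \cite{CS} extended it to self-dual complexes of sheaves. J.-P. Brasselet, J. Sch\"urmann and S. Yokura \cite{BSY} attached a homology Hirzebruch class to a Hodge module by means of its filtered de Rham complex. Constant coefficients give a class $T_{y,*}(X)$, and the intersection complex gives a class $IT_{y,*}(X)$. These two agree on rational homology manifolds.

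\subsection{The conjecture for algebraic varieties}
It was conjectured in \cite[Remark 0.1]{BSY} that $T_{1,*}(X)=L_*(X)$ for compact algebraic rational homology manifolds. The general form of the conjecture, discussed in \cite[Remark 5.4]{BSY} and going back to Cappell and Shaneson, is the equality
$$IT_{1,*}(X)=L_*(X)$$
for compact pure-dimensional varieties. The main results on it are the following.
\begin{itemize}
\item[$-$] J. Fern\'andez de Bobadilla and I. Pallar\'es \cite{FP} proved it for projective rational homology manifolds, through an identity of cobordism classes of self-dual complexes.
\item[$-$] With M. Saito \cite{FPS}, they extended this to compact algebraic rational homology manifolds.
\item[$-$] Schubert varieties in Grassmannians were treated in \cite{BSW}. Toric varieties, threefolds and several other families were treated in \cite{AMS}.
\item[$-$] S. Tan \cite{Tan} proved it for all compact algebraic varieties, with coefficients in any algebraic mixed Hodge module.
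\end{itemize}
Tan reduces to a variation of Hodge structure on a smooth projective variety, and then passes to a smooth projective ramified cover. A general complex space has no projective model, and no ample divisors with which to build such a cover. Moreover, the known proof in degree zero rests on the Hodge-Riemann relations in intersection cohomology, which are not available for a general compact complex space.

\subsection{Main results}
We show that neither algebraicity nor compactness is needed. The two classes are defined for complex spaces in Section \ref{sec:classes}.

\begin{teo}\label{teo:main}
Let $X$ be a complex analytic space of pure dimension. Then
$$IT_{1,*}(X)=L_*(X)$$
in the rational Borel-Moore homology of $X$. More generally, let $\V$ be a polarized variation of Hodge structure with quasi-unipotent local monodromy on a smooth dense Zariski open subset of $X$, and let $h$ be the Hermitian form of the polarization. Then
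$$IT_{1,*}(X;\V)=L_*(X;\V,h).$$
\end{teo}

By Theorem \ref{teo:saito}(i) and additivity, the second equality covers all polarizable Hodge modules. For compact algebraic $X$ it is the theorem of \cite{Tan}, written with Hermitian instead of real pairings.

Let $IC^H_X$ be the intersection Hodge module of $X$, and put $I\Omega_X^p=\Gr^p_F\DR(IC_X^H)[p-\dim X]$. This complex is $\Omega^p_X$ when $X$ is smooth.

\begin{coro}\label{cor:main}
Let $X$ be a complex analytic space of pure dimension.
\begin{enumerate}
\item[(i)] If $X$ is a rational homology manifold, then $T_{1,*}(X)=L_*(X)$, where $T_{1,*}(X)$ is the Hirzebruch class of the constant Hodge module.
\item[(ii)] If $X$ is compact, then its intersection cohomology signature is
$$\sigma(X)=\sum_p\chi(X,I\Omega_X^p).$$
\end{enumerate}
\end{coro}

The proof of Theorem \ref{teo:main} has a topological half and a Hodge-theoretic half.

\subsubsection{\textbf{\em A signature formula for normal crossings}}\label{sub:formula}
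Let $M$ be a closed oriented smooth manifold of dimension $2m$. Let $D_1,\dots,D_r$ be closed cooriented submanifolds of codimension two in general position. Put $D=\bigcup_j D_j$ and $D_I=\bigcap_{j\in I}D_j$, with $D_\emptyset=M$. Let $\V$ be a complex local system on $M\setminus D$ with a flat Hermitian form $h$, possibly indefinite. We denote by $\sigma(M;\V,h)$ the signature of the Hermitian form $i^{m^2}\int_M h(a\cup b)$ on $IH^m(M;\V)$.

Write the monodromy around $D_j$ as $\exp(-2\pi iR_j)$, where the eigenvalues of $R_j$ have real part in $[0,1)$. By uniqueness of this logarithm, the $R_j$ are self-adjoint for $h$ and commute near the crossings. Present $D_j$, in a neighborhood, as the zero set of a transverse section of a complex line bundle, compatibly with the coorientation. Let $\theta_j$ be the argument of this section in a local trivialization. For a multivalued flat section $s$, the section
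\begin{equation}\label{eq:frame}
\exp\Big(i\sum_j\theta_jR_j\Big)s
\end{equation}
is single-valued. These frames extend $(\V,h)$ to a smooth Hermitian bundle $(E,h)$ on $M$, and the $R_j$ are constant in them. Setting $R_I=\prod_{j\in I}R_j$, we obtain Hermitian bundles on the $D_I$:
$$E_I=R_I(E|_{D_I}),\qquad h_I(R_Ia,R_Ib)=h(R_Ia,b).$$
Two presentations of $D_j$ can be joined by a path near $D_j$. Hence the class $[E_I,h_I]\in K^0(D_I)$ does not depend on the presentation.

\begin{teo}\label{teo:sign}
For every $(M,D,\V,h)$ as above,
$$\sigma(M;\V,h)=\sum_I\int_{D_I}\ch^{(2)}[E_I,h_I]\;L(TD_I),\qquad\text{where }\ch^{(2)}=\sum_k2^k\ch_k .$$
\end{teo}

For $D=\emptyset$ this is the formula of Atiyah \cite{At}, Lusztig \cite{Lu} and Meyer \cite{Me}. The closest earlier result is \cite[Theorem C]{Tan}, a formula of the same shape on a finite cover, for local systems induced by variations of Hodge structure on a projective variety. It is proved there by Rees deformations and a comparison of $L$-theory with $K$-theory.

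Theorem \ref{teo:sign} assumes no complex structure, no Hodge structure and nothing about the monodromy, and its proof is different. We write down a self-dual differential on $\bigoplus_I\Omega^*(D_I;E_I)[-|I|]$ that computes intersection cohomology and differs from a sum of connections by a bounded operator. This construction occupies Section \ref{sec:sign}.

\subsubsection{\textbf{\em Hodge filtrations on the images of the residues}}
When $\V$ is a variation of Hodge structure, the bundles $E_I$ carry Hodge filtrations. In Section \ref{sec:hodge} we show that the graded pieces of these filtrations determine both $IT_{1,*}$ and $[E_I,h_I]$. This half rests on the work of Cattani, Kaplan and Schmid \cite{CK,CKS}, Kashiwara and Kawai \cite{KK}, and Saito \cite{Sa2}. Its algebraic counterpart, including the idea of truncating the logarithmic distance to the divisor, is in \cite[Sections 3 and 4]{Tan}. We give the arguments in a form that uses only local covers.

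\subsection{Background}
We use the following results of Saito. They were established for complex analytic spaces, without a K\"ahler hypothesis.

\begin{teo}[{\cite[5.2.12, 5.3.1]{Sa1}, \cite[3.21]{Sa2}}]\label{teo:saito}\
\begin{enumerate}
\item[(i)] A variation $\V$ as in Theorem \ref{teo:main} extends uniquely to a Hodge module with perverse sheaf $IC_X(\V)[\dim X]$. Their polarizations correspond, up to a sign that depends only on the dimension and the weight. Every polarizable Hodge module is a locally finite direct sum of such extensions on closed subspaces.
\item[(ii)] Let $\pi\colon Y\to X$ be projective, let $\ell$ be the Chern class of a relatively ample line bundle, and let $\cM$ be a polarized Hodge module on $Y$. Then the filtered direct image of $\cM$ is strict, the $\cH^k\pi_*\cM$ are Hodge modules, and $\ell^k\colon\cH^{-k}\pi_*\cM\to(\cH^k\pi_*\cM)(k)$ is an isomorphism. The pairing induced by $\ell^k$ and the polarization of $\cM$ polarizes the primitive part $\cP^{-k}\subset\cH^{-k}\pi_*\cM$, up to a sign that depends only on $k$.
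\end{enumerate}
\end{teo}

\subsection*{Conventions}
(i) Complex spaces are reduced, Hausdorff, second countable and of finite dimension. A Zariski open set is the complement of a closed analytic set. We write $H_k(X)=H^k_c(X;\Q)^*$ for Borel-Moore homology. It is the inverse limit of the groups $H_k(X')$ over the relatively compact open sets $X'\subset X$. Direct images under closed inclusions are omitted from the notation.

(ii) The complex $IC_X(\V)$ is normalized to be generically $\V$ in degree zero. Hodge structures have coefficients in a subfield of $\R$, and Hodge filtrations are decreasing.

(iii) We write $i=\sqrt{-1}$. Hermitian forms are non-degenerate and linear in the first variable. If $E=E^+\oplus E^-$ is an orthogonal splitting into a positive and a negative subbundle, then $[E,h]=[E^+]-[E^-]$.

(iv) A filtration $F$ is \emph{polarized} by $h$ if $F^p=\bigoplus_{k\ge p}H^k$ for an orthogonal decomposition with $(-1)^kh$ positive on $H^k$. A polarization $S$ of a variation gives a flat Hermitian form $h$ with this property, after multiplying $S(a,\bar b)$ by a power of $i$. This is the form in Theorem \ref{teo:main}.

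\section{Two characteristic classes of complex spaces}\label{sec:classes}

\subsection{Hirzebruch classes}
Let $G_0(X)$ be the Grothendieck group of coherent analytic sheaves. R. Levy's Riemann-Roch theorem \cite{Le}, followed by the Chern character, gives a homomorphism $td_*\colon G_0(X)\to H_{2*}(X)$. It commutes with proper direct images, and it sends a vector bundle $W$ on a manifold $Y$ to $\ch(W)\operatorname{td}(TY)\cap[Y]$.

Over a relatively compact open set $X'$, the class of a coherent sheaf $\cF$ on $X$ is a finite combination of proper direct images of vector bundles on manifolds. This follows from resolution of singularities and induction on the support. The two properties above therefore make the classes $td_*(\cF|_{X'})$ compatible under restriction. For non-compact $X$ we understand $td_*(\cF)$ as their limit. Thus $td_*$ also commutes with restriction to open sets.

Let $\widetilde{td}_*$ be $td_*$ followed by multiplication by $2^{-k}$ on $H_{2k}$. Since $(1+e^{-x})/(1-e^{-x})=\coth(x/2)$, we have
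\begin{equation}\label{eq:toddL}
\widetilde{td}_*\Big(\sum_q[\Omega^q_Y\otimes W]\Big)=\ch^{(2)}(W)\,L(TY)\cap[Y].
\end{equation}

For a Hodge module $\cM$ on $X$, the cohomology sheaves of $\Gr^p_F\DR(\cM)$ are coherent $\cO_X$-modules, independent of local embeddings. Locally, almost all of them vanish. Put
$$\lambda(\cM)=\sum_{p,k}(-1)^{p+k}[\cH^k\Gr_F^p\DR(\cM)]\in G_0(X).$$
Then $\lambda(\cM(1))=-\lambda(\cM)$. If $\cM$ extends the variation $\V$ and $n=\dim X$, we define, as in \cite{BSY},
$$\lambda(X;\V)=(-1)^n\lambda(\cM),\qquad IT_{1,*}(X;\V)=\widetilde{td}_*\,\lambda(X;\V).$$
The constant variation gives $IT_{1,*}(X)$.

\subsection{$L$-classes}
We use the construction of \cite{GM1,CS} with compact supports. Let $\cF$ be a bounded constructible complex of $\C$-vector spaces on $X$, with a perfect graded Hermitian pairing $\cF\otimes\overline{\cF}\to\mathbb D_X[-2n]$. Here $\mathbb D_X$ is the dualizing complex.

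Let $\xi\in H_c^{2k}(X;\Q)$. By Serre's theorem on stable cohomotopy, a suspension of some non-zero multiple $a\xi$ is the pullback of the generator under a map
$$f\colon X\times\R^{2l}\to S^{2k+2l}$$
that equals the base point outside a compact set. Take $f$ smooth and transverse, on the strata of a Whitney stratification, to a point other than the base point. The fibre $M$ over that point is compact and normally framed; we call it a \emph{slice}. Put $m=n-k$. The restricted pairing on $H^m(M;\cF)$, multiplied by $i^{m^2}$, is Hermitian. By bordism invariance of its signature, there is a unique class $L_*(\cF)\in H_{2*}(X)$ such that this signature always equals $a\langle\xi,L_*(\cF)\rangle$.

If $\dim X=n$, a Hermitian form $h$ on a generically defined local system $\V$ extends uniquely to such a pairing on $IC_X(\V)$. This defines $L_*(X;\V,h)$. For constant coefficients it is the Goresky-MacPherson class $L_*(X)$. We need three standard properties, all read off on slices.
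\begin{enumerate}
\item[(L1)] $L_*$ is additive for orthogonal sums. It commutes with restriction to open sets and, by proper base change, with proper direct images.
\item[(L2)] $L_*(\cF)=L_*({}^p\cH^n(\cF)[-n])$, see \cite{CS}.
\item[(L3)] Let $\cF=IC_Z(\W)[-s]$ with $\dim Z=n-s$, and let $b$ be the form induced on $\W$ by the pairing on $\cH^s(\cF)$. Then $L_*(\cF)=L_*(Z;\W,i^{s^2}b)$.
\end{enumerate}
In (L3), the Koszul sign of the shift is absorbed by the identity $i^{(m+s)^2}=(-1)^{ms}\,i^{m^2}i^{s^2}$.

\section{Proof of Theorem \ref{teo:sign}}\label{sec:sign}

We first build a complex on a disc, together with a substitute for contraction with the rotation field. The contraction lets us glue these complexes along disc bundles. We then identify the result with the intersection complex and compute its signature as an index.

\subsection{A complex on the disc}
Let $\Psi$ and $\Phi$ be finite-dimensional Hermitian spaces, with mutually adjoint maps $u\colon\Psi\to\Phi$ and $v\colon\Phi\to\Psi$. Write $R$ for both $vu$ and $uv$, and assume that its eigenvalues have real part in $[0,1)$. Let $\Delta$ be a disc of radius greater than $1$, with polar coordinates $(r,\theta)$. Consider the graded space
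$$\cA(\Delta)=(\Omega^*(\Delta)\otimes\Psi)\oplus\Phi[-1],$$
where $\Omega^*$ denotes smooth forms. When one argument has compact support, set
\begin{equation}\label{eq:pair1}
\langle\omega+\varphi,\omega'+\varphi'\rangle=\int_\Delta h_\Psi(\omega\wedge\omega')-2\pi i\,h_\Phi(\varphi,\varphi').
\end{equation}
An operator $T$ is \emph{skew} if $\langle Tx,y\rangle+(-1)^{|T||x|}\langle x,Ty\rangle=0$. Let $\iota$ and $\mathcal L$ be contraction and Lie derivative along $\partial_\theta$. Extend $d$, $\iota$ and $\mathcal L$ by zero on $\Phi$, and put $\bL=\mathcal L+iR$.

\begin{lem}\label{lem:disc}
There are operators $\bd$ and $\bi$ on $\cA(\Delta)$, of degrees $1$ and $-1$, that commute with rotations, are functorial in the diagram $(\Psi,\Phi,u,v)$, and have the following properties.
\begin{enumerate}
\item[(i)] $\bd^2=\bi^2=0$ and $\bd\bi+\bi\bd=\bL$.
\item[(ii)] $\bd$ and $\bi$ are skew.
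\item[(iii)] On $r>1$ we have $\bd=d+iR\,d\theta\wedge$ and $\bi=\iota$. The restrictions of $\bd x$ and $\bi x$ to $r\le1$ depend only on that of $x$. Here $\Phi$ is placed at the origin.
\item[(iv)] $\bd-d$ and $\bi$ are bounded for the Sobolev norm $H^s$, for every integer $s\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth real function $\rho(r)$ equal to $0$ for $r\le1/2$ and to $1$ for $r\ge1$, and put $\chi=1-\rho$. Write forms as $f$, $a\,dr+b\,d\theta$ and $c\,dr\wedge d\theta$. We define the operators on each Fourier mode $\mathcal L=ik$.

\smallskip
\textsc{Case $k\ne0$}. The spectrum of $1+R/k$ lies in the open right half-plane, so its real powers are defined and self-adjoint. Let $G$ multiply $f$ and $a$ by $(1+R/k)^{-\rho/2}$, and multiply $b$ and $c$ by $(1+R/k)^{\rho/2}$. Then $G$ preserves (\ref{eq:pair1}) and is the identity near the origin. Put
$$\bd=GdG^{-1},\qquad\bi=(1+R/k)\,G\iota G^{-1}.$$
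Properties (i)--(iii) follow from $d\iota+\iota d=ik$ and the skewness of $d$ and $\iota$. Up to sign, the coefficients of $\bd-d$ are
$$ik\big((1+R/k)^\rho-1\big)\quad\text{and}\quad\tfrac12\rho'\log(1+R/k),$$
and $\bi=(1+R/k)^{\chi}\,\iota$. These multipliers and all their $r$-derivatives are bounded uniformly in $k$. Near the origin the first two vanish and the last is independent of $r$. Rotations act unitarily on $H^s$, so (iv) holds on the sum of the non-zero modes.

\smallskip
\textsc{Case $k=0$}. This mode includes $\Phi$. The coefficients are functions of $r$, and $b(0)=0$. Below, integrals are with respect to $dr$, over $[0,1]$ if no limits are shown. Define
\begin{align*}
Pf&=(1-\chi^2)f-\chi\int_0^r\rho'f,& Qc&=\chi\int_0^r\chi c,\\
P^ta&=(1-\chi^2)a-\rho'\int_r^1\chi a,& Q^ta&=\chi\int_r^1\chi a.
\end{align*}
As the notation suggests, $P^t$ and $Q^t$ are the transposes of $P$ and $Q$. Put
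\begin{align*}
\bd f&=f'\,dr+iRPf\,d\theta+u\textstyle\int\rho'f,\\
\bd(a\,dr+b\,d\theta+\varphi)&=(b'-iRP^ta-i\rho'v\varphi)\,dr\wedge d\theta,\\
\bi(a\,dr+b\,d\theta+\varphi)&=b-iRQ^ta+i\chi v\varphi,\\
\bi(c\,dr\wedge d\theta)&=-c\,dr+iRQc\,d\theta-u\textstyle\int\chi c.
\end{align*}
Property (iii) is clear. In (ii), the terms containing $R$ cancel by transposition, and those containing $u$ and $v$ cancel because of the factor $-2\pi i$ in (\ref{eq:pair1}).

For (i), differentiation and integration by parts give
\begin{align}
Pf-Q^tf'&=f-\chi\textstyle\int\rho'f,& P^ta-(Q^ta)'&=a,\label{eq:id1}\\
Pf+Qf'&=f-\chi f(0),& Qa+Q^ta&=\chi\textstyle\int\chi a.\label{eq:id2}
\end{align}
From (\ref{eq:id1}) we get $\bi\bd f=iRf$, and also $(Pf)'-P^tf'=\rho'\int\rho'f$, which says that $\bd^2f=0$. The two identities on the right give $\bi^2=0$ and $\bd\bi=iR$ in degree two.

Now let $x=a\,dr+b\,d\theta+\varphi$, and write $g=\bi x$ and $\bd x=c\,dr\wedge d\theta$. Then $g(0)=iv\varphi-iR\int\chi a$. The three components of $\bd\bi x+\bi\bd x$ are
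\begin{gather*}
g'-c=iRa,\\
iR(Pg+Qc)=iR\big(g-\chi g(0)-iRQa\big)=iRb,\\
u\big(\textstyle\int\rho'g-\int\chi c\big)=u\big(g(0)+iR\int\chi a\big)=iR\varphi.
\end{gather*}
This proves (i).

In (iv), only $Q$ and $Q^t$ need an argument at the origin. The projection of an invariant $1$-form to $a\,dr$ is an average over a reflection, hence bounded. The function $\int_r^1\chi a$ has compact support and differential $-\chi a\,dr$, which bounds its Sobolev norms. The form $\beta=(\int_0^r\chi c)\,d\theta$ is bounded pointwise by a multiple of the $L^2$ norm of $c\,dr\wedge d\theta$, by the Cauchy-Schwarz inequality. It satisfies $d\beta=\chi c\,dr\wedge d\theta$ and $d{*\beta}=0$, so interior elliptic estimates bound $\chi\beta$ in every $H^s$.
\end{proof}

\subsection{A complex on the manifold}
Choose tubular neighborhoods $T_j\to D_j$ that are bundles of discs $\Delta$ of radius $3$, with structure group $U(1)$ and a connection. We take them compatible in the following sense. For each $J$, the intersection $\bigcap_{j\in J}T_j$ is the fibre product over $D_J$ of the bundles $T_j|_{D_J}$. On it, the projection, radius $r_j$, circle action and connection form of $T_j$ are those of the $j$-th factor. Such systems are constructed in the usual way by descending induction on $|J|$; compare the regularizations of \cite{FMZ}. We use their angular coordinates in (\ref{eq:frame}), and we set $r_j=\infty$ outside $T_j$.

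Let $\gamma_j\colon M\to M$ be a smooth map that acts radially on the discs of $T_j$, collapses $r_j\le1$ to the centre, is a diffeomorphism from $r_j>1$ onto $r_j>0$, and is the identity for $r_j\ge2$. These maps commute. Let $\gamma$ be their composition. With anticommuting symbols $e_j$ of degree one, define a graded sheaf on $M$ by
$$\cA(O)=\bigoplus_I\Omega^*(D_I\cap\gamma^{-1}O;E_I)\,e_I .$$
It is fine, since smooth functions act on it through $\gamma^*$. Pair $\cA(O)$ with the compactly supported sections $\cA_c(O)$ by making different summands orthogonal and setting, for $s=|I|$,
\begin{equation}\label{eq:pair2}
\langle\alpha e_I,\beta e_I\rangle=(-1)^{s|\beta|+s(s-1)/2}(-2\pi i)^s\int_{D_I}h_I(\alpha\wedge\beta).
\end{equation}

A \emph{chart} is a set $B\times\Delta^J$ obtained by trivializing the disc bundles over a ball $B\subset D_J$ on which $r_k>1$ for all $k\notin J$. Charts have the form $\gamma^{-1}O$ and cover $M$. In a chart, the frames (\ref{eq:frame}) trivialize $E$ with fibre $\Psi$, say, and $E_I$ has fibre $R_I\Psi$. For $j\in J\setminus I$ we have maps
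$$u_j=R_j\colon R_I\Psi\to R_{I\cup j}\Psi,\qquad v_j\colon R_{I\cup j}\Psi\hookrightarrow R_I\Psi .$$
They are adjoint for $h_I$ and $h_{I\cup j}$, both of their compositions are $R_j$, and maps with different indices commute.

Write the $j$-th connection form as $d\theta_j+A_j$, with $A_j$ a real $1$-form on $B$. We identify forms on the chart with the completed tensor product of forms on its factors by substituting $d\theta_j+A_j$ for $d\theta_j$. This substitution is the algebra automorphism $\exp(\sum A_j\iota_j)$, so it is smooth at the centres of the discs. Under this identification, the exterior derivative becomes
\begin{equation}\label{eq:usual}
d_B+\sum_{j\in J}(d_j-A_j\mathcal L_j+dA_j\,\iota_j),
\end{equation}
and (\ref{eq:pair2}) is the graded tensor product of the pairings (\ref{eq:pair1}) with integration over $B$.

Applying Lemma \ref{lem:disc} in the $j$-th variable gives operators $\bd_j$, $\bi_j$ and $\bL_j$. By functoriality, operators with different indices commute in the graded sense. Define
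\begin{equation}\label{eq:global}
\bd=d_B+\sum_{j\in J}(\bd_j-A_j\bL_j+dA_j\,\bi_j).
\end{equation}

\begin{lem}\label{lem:global}
Formula (\ref{eq:global}) defines a skew differential on the sheaf $\cA$. If $d_0$ is the direct sum of any connections on the bundles $E_I$, then $\bd-d_0$ is bounded on $\cA(M)$ for every norm $H^s$ with $s\ge0$ an integer.
\end{lem}

\begin{proof}
Changing $\theta_j$ to $\theta_j+\phi$, for a function $\phi$ on $B$, changes $A_j$ to $A_j-d\phi$. It transforms the coefficients of a section by $\exp(-\phi\bL_j)$. Since $\bL_j$ commutes with all $\bd_k$ and $\bi_k$, the operator (\ref{eq:global}) does not depend on the trivializations.

Where $r_j>1$, the $j$-th term of (\ref{eq:global}) is the $j$-th term of (\ref{eq:usual}) plus the connection form of $\V$ in that direction, by Lemma \ref{lem:disc}(iii). By compatibility of the tubular neighborhoods, (\ref{eq:global}) agrees there with the formula for $J\setminus j$. So the formulas glue.

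Lemma \ref{lem:disc}(i) gives
\begin{equation}\label{eq:conj}
\bd=\exp\Big(-\sum A_j\bi_j\Big)\Big(d_B+\sum\bd_j\Big)\exp\Big(\sum A_j\bi_j\Big),
\end{equation}
by the conjugation familiar from equivariant de Rham theory \cite{MQ}. Hence $\bd^2=0$. Using a partition of unity pulled back by $\gamma$, we may check skewness and boundedness in charts. There they follow from Lemma \ref{lem:disc}(ii) and (iv), and from comparing (\ref{eq:global}) with (\ref{eq:usual}).
\end{proof}

\subsection{Comparison with the intersection complex}

\begin{lem}\label{lem:IC}
The complex $(\cA,\bd)$ represents $IC_M(\V)$, and (\ref{eq:pair2}) induces the intersection pairing of $h$.
\end{lem}

\begin{proof}
The map $\gamma$ restricts to a diffeomorphism from $\{r_j>1\text{ for all }j\}$ onto $M\setminus D$, isotopic to the inclusion. So on $M\setminus D$ the complex $\cA$ is the de Rham resolution of $\V$, with its usual pairing.

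Consider a point that lies exactly on the $D_j$ with $j\in J\ne\emptyset$. It has a basis of neighborhoods $O$ with $\gamma^{-1}O=B\times\Delta^J$, where the discs have radius slightly greater than $1$. By (\ref{eq:conj}) we may use the differential $d_B+\sum\bd_j$. We simplify one disc at a time. All the contractions used below are continuous and commute with the operators in the other variables. The sum of the non-zero Fourier modes is contracted by $\bi\bL^{-1}$, with or without compact supports. This leaves the invariant part.

Without support conditions, the forms $b\,d\theta$ and $c\,dr\wedge d\theta$ make up a subcomplex, which is contracted by $\int_0^r$. The quotient contains the subcomplex $[u\colon\Psi\to\Phi]$ given by constant functions and $\Phi$. What remains is again contracted by $\int_0^r$. Hence $\cA(O)$ is quasi-isomorphic to
$$\Big(\bigoplus_{I\subset J}R_I\Psi\,e_I,\ \sum_j u_je_j\Big).$$
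This is compatible with shrinking $O$, so $\cA$ is constructible. Since $u_j$ is onto, $H^k(\cA(O))=0$ for $k\ge|J|$.

With compact supports, the elements $\varphi$, $b\,d\theta$ and $c\,dr\wedge d\theta$ make up a subcomplex. The quotient is contractible, because $f\mapsto f'dr$ is bijective on invariant forms with compact support. Integrating $c$ maps the subcomplex onto $[-iv\colon\Phi\to\Psi]$, placed in degrees $1$ and $2$, and the kernel is contracted by $\int_0^r$. Hence $\cA_c(O)$ is quasi-isomorphic to a complex that starts in degree $\dim B+|J|=2m-|J|$. Its first differential is injective, since the $v_j$ are. So $H^k(\cA_c(O))=0$ for $k\le2m-|J|$.

These are the support and cosupport conditions that characterize $IC_M(\V)$ \cite{GM2}. Since $\cA$ is fine, $O\mapsto\cA_c(O)^*$ represents its Verdier dual. Thus (\ref{eq:pair2}) gives a morphism from $IC_M(\V)$ to its shifted conjugate dual $IC_M(\overline\V^*)$. Such a morphism is determined by its restriction to $M\setminus D$, where it is $h$.
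\end{proof}

\subsection{Proof of Theorem \ref{teo:sign}}
For $x\in\cA(M)$ of degree $p$, put $\mathfrak q(x,y)=i^{p(p-1)+m}\langle x,y\rangle$. Skewness of $\bd$ becomes
$$\mathfrak q(\bd x,y)=-\mathfrak q(x,\bd y).$$
If $\alpha$ has degree $k$ and $s=|I|$, then (\ref{eq:pair2}) gives
\begin{equation}\label{eq:q}
\mathfrak q(\alpha e_I,\beta e_I)=(2\pi)^s\,i^{k(k-1)+m-s}\int_{D_I}h_I(\alpha\wedge\beta).
\end{equation}

Choose Riemannian metrics on the $D_I$, splittings $E_I=E_I^+\oplus E_I^-$, and connections that preserve $h_I$ and these splittings. Let $d_0$ be the sum of the connections. Let $\tau$ act on $k$-forms with values in $E_I^\pm$ as $\pm i^{k(k-1)+m-s}\,*$. Apart from the sign $\pm$, this is the usual involution of the signature operator of $D_I$. It takes total degree $p$ to $2m-p$.

By (\ref{eq:q}), the form $\mathfrak q(x,\tau y)$ is an $L^2$ inner product. For this product, the adjoint of $\bd$ is $-\tau\bd\tau$, and likewise for $d_0$. The operators
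$$\mathbf D=\bd-\tau\bd\tau,\qquad D_0=d_0-\tau d_0\tau$$
anticommute with $\tau$, and $D_0$ is a direct sum of twisted signature operators on closed manifolds.

By Lemma \ref{lem:global}, $\mathbf D-D_0$ is bounded on every $H^s$. Hence $\mathbf D$ is self-adjoint with domain $H^1$ and has compact resolvent. If $\mathbf Dx$ is smooth, then $x$ is smooth, by repeated use of elliptic regularity for $D_0$. Therefore $\cA(M)=\ker\mathbf D\oplus\mathbf D\cA(M)$. Together with $\bd^2=0$ and Lemma \ref{lem:IC}, this gives
$$\ker\mathbf D=\ker\bd\cap\ker\bd^*\cong IH^*(M;\V).$$

Let $\mathbf D^+$ be the restriction of $\mathbf D$ to the $+1$-eigenspace of $\tau$. Its index is the trace of $\tau$ on $\ker\mathbf D$. Only degree $m$ contributes to this trace, and there the trace is the signature of $\mathfrak q$, which is $\sigma(M;\V,h)$. On the other hand, $\mathbf D^+-D_0^+$ is compact from $H^1$ to $L^2$. The twisted signature theorem \cite{AS}, applied to each $E_I^\pm$, now gives
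$$\sigma(M;\V,h)=\operatorname{ind}D_0^+=\sum_I\int_{D_I}\big(\ch^{(2)}E_I^+-\ch^{(2)}E_I^-\big)L(TD_I).$$
This proves Theorem \ref{teo:sign}. \qed

\begin{coro}\label{cor:L}
Let $D=D_1\cup\dots\cup D_r$ be a normal crossing divisor on a complex manifold $Y$, with each $D_j$ smooth. For any Hermitian local system $(\V,h)$ on $Y\setminus D$,
$$L_*(Y;\V,h)=\sum_I\ch^{(2)}[E_I,h_I]\,L(TD_I)\cap[D_I].$$
\end{coro}

\begin{proof}
A slice $M\subset Y\times\R^{2l}$ is a closed manifold transverse to every $D_I\times\R^{2l}$. The intersection complex and the bundles $E_I$ restrict to those of $M$. The submanifold $M\cap(D_I\times\R^{2l})$ is normally framed in $D_I\times\R^{2l}$, so its $L$-class is the pullback of $L(TD_I)$. Theorem \ref{teo:sign} then says that the two sides take the same value on the cohomology class represented by the slice.
\end{proof}

\begin{re}
As a check on the signs, take a positive local system of rank one on $\mathbb P^1$ minus $k>0$ points, with residues in $(0,1)$ of sum $d$. Then $\deg E=-d$, and Theorem \ref{teo:sign} gives $-2d+k$. This agrees with $h^{1,0}-h^{0,1}=(k-1-d)-(d-1)$.
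\end{re}

\section{A computation along a normal crossing divisor}\label{sec:hodge}

Let $(Y,D)$ be as in Corollary \ref{cor:L}, with $\dim Y=n$. Let $(\V,F,h)$ be a polarized variation of Hodge structure on $Y\setminus D$. We assume that its local monodromies have altogether finitely many eigenvalues, all of them roots of unity. Let $\cE$ be the Deligne extension with residue eigenvalues in $[0,1)$, and put $\cE_I=R_I(\cE|_{D_I})$.

\subsection{Filtrations on the images of the residues}\label{sub:local}
We work in a small polydisc where $D=\{z_1\cdots z_l=0\}$. Let $\Psi$ be the space of multivalued flat sections. Write $R_j=S_j+N_j$ for the semisimple and nilpotent parts, and use the multi-index notation $z^R=\prod_{j\le l}z_j^{R_j}$. Then $\cE=\cO\otimes z^R\Psi$.

Choose an integer $\mu>0$ such that the $\mu S_j$ have integer eigenvalues. Put $z_j=w_j^\mu$ for $j\le l$, and $z_j=w_j$ otherwise. By the nilpotent orbit theorem \cite{Sc}, the Hodge filtration is $z^N\tF(w)$, where $\tF$ is a holomorphic family of filtrations of $\Psi$ on the whole polydisc. Since the Hodge filtration is single-valued in $z$, we have
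\begin{equation}\label{eq:equiv}
\tF(\zeta w)=\zeta^{\mu S}\tF(w)
\end{equation}
for every $l$-tuple $\zeta$ of $\mu$-th roots of unity.

Fix $I\subset\{1,\dots,l\}$. For $\alpha\in[0,1)^I$, let $\Psi_\alpha$ be the joint eigenspace of the $S_j$ with $j\in I$. Put $I_\alpha=\{j\in I:\alpha_j=0\}$ and $N_\alpha=\prod_{j\in I_\alpha}N_j$. Then $R_I\Psi=\bigoplus_\alpha N_\alpha\Psi_\alpha$.

On $\{w_I=0\}$, the filtration $\tF$ is the direct sum of its intersections with the $\Psi_\alpha$, by (\ref{eq:equiv}). At each point of this set, the $N_j$ with $j\in I$ are morphisms of type $(-1,-1)$ of the limit mixed Hodge structure. Their products are therefore strict, and
\begin{equation}\label{eq:strict}
\tF_I^p:=\tF^p\cap R_I\Psi=\bigoplus_\alpha N_\alpha\big(\tF^{p+|I_\alpha|}\cap\Psi_\alpha\big).
\end{equation}
The dimension of the intersection is upper semicontinuous, and that of the image is lower semicontinuous. So the $\tF^p_I$ are subbundles over $\{w_I=0\}$.

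By averaging over $\zeta$, we find a holomorphic frame of $R_I\Psi$ adapted to $\tF_I$ whose members $g$ satisfy $g(\zeta w)=\zeta^{\mu(S-\beta)}g(w)$. Here $\beta\in[0,1)^l$ is the eigenvalue of $S$ on $g(0)$. Suppose that a monomial $w^\nu$ occurs in the component of $g$ with eigenvalue $\beta'$. Then $\nu_j\equiv\mu(\beta_j'-\beta_j)$ modulo $\mu$ for $j\le l$. Since $|\beta'_j-\beta_j|<1$, it follows that
\begin{equation}\label{eq:exponents}
\nu_j/\mu-(\beta'_j-\beta_j)\in\mathbb Z_{\ge0},\qquad\text{and}\qquad\beta_j'=\beta_j\ \text{ if }\nu_j=0 .
\end{equation}
So the vectors $z^{\beta-S}g(w)$ are holomorphic in $z\in D_I$; the factors with $j\in I$ act trivially on $g$ and are omitted. These vectors have the same determinant as the $g(w)$. They therefore form a frame of $\cE_I=\cO_{D_I}\otimes z^RR_I\Psi$. Those that come from $\tF_I^p$ span a subbundle $F^p\cE_I$, which is the extension of $\prod_{j\notin I}z_j^{-S_j}\,\tF_I^p$.

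\subsection{An identity in the Grothendieck group of coherent sheaves}

\begin{propo}\label{prop:G0}
The filtrations $F^p\cE_I$ are independent of the coordinates, and
$$\lambda(Y;\V)=\sum_{I,p,q}(-1)^p\,[\Omega^q_{D_I}\otimes\Gr_F^p\cE_I]\in G_0(Y).$$
\end{propo}

\begin{proof}
The left $\mathcal D$-module underlying the Hodge module is the submodule $\cM\subset\cE(*D)$ generated by $\cE$. Its local sections are the meromorphic sections
\begin{equation}\label{eq:M}
\sum_\nu z^{\nu+R}s_\nu\qquad\text{with}\quad s_\nu\in R_{\{j\,:\,\nu_j<0\}}\Psi .
\end{equation}
The Kashiwara-Malgrange filtration $V_j^a\cM$ consists of the sections in which only eigenvalues $\ge a$ of $\nu_j+S_j$ occur. We use three facts from \cite[Section 3.2]{Sa1} and \cite[Section 3.b]{Sa2}.
\begin{enumerate}
\item[(a)] We have $\partial_jF^p\cM\subset F^{p-1}\cM$. A section of $\bigcap_jV_j^{>-1}\cM$ lies in $F^p\cM$ if it does so off $D$.
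\item[(b)] For $a<0$, the map $\partial_j\colon F^p\Gr^a_{V_j}\cM\to F^{p-1}\Gr_{V_j}^{a-1}\cM$ is bijective.
\item[(c)] The filtrations $F,V_1,\dots,V_l$ are compatible, that is, they generate a distributive lattice of subsheaves.
\end{enumerate}

Place the de Rham complex $\Omega^\bullet_Y\otimes\cM$ in degrees $0,\dots,n$, filtered by $\Omega_Y^q\otimes F^{p-q}\cM$. Let $\cK$ be its intersection with $\Omega_Y^\bullet(\log D)\otimes\cE$, with the induced filtration. Locally, $\cK$ is defined by one condition for each $j\le l$: the coefficient of $dz_K$ lies in $V_j^{-1}$ if $j\in K$, and in $V_j^0$ otherwise.

Impose these conditions one at a time. At the $j$-th step, the quotient complex has an exhaustive filtration whose graded pieces are cones of maps $\partial_j\colon\Gr^a_{V_j}\to\Gr_{V_j}^{a-1}$ with $a<0$. These are taken on the subsheaves defined by the earlier conditions. Such a map is an isomorphism for $F$, by (b), and for each $V_k$ with $k\neq j$, by (\ref{eq:M}). By (c) it is a filtered isomorphism on those subsheaves. Thus the inclusion of $\cK$ is a filtered quasi-isomorphism, and
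\begin{equation}\label{eq:lambdaK}
\lambda(Y;\V)=\sum_{p,q}(-1)^{p+q}[\Gr^p_F\cK^q].
\end{equation}

Now filter $\cK^q$ successively by the globally defined finite filtrations $V_j^0\subset\dots\subset V_j^{-1}$ of its coefficients. By the local description of $\cK$ and by (c), the graded pieces are
$$\Omega_{D_I}^{q-|I|}\otimes\det N^*_{D_I}\otimes\cM_{I,\alpha},\qquad\alpha\in[0,1)^I .$$
Here $N^*_{D_I}$ is the conormal bundle, and $\cM_{I,\alpha}$ is obtained from $\cM$ by taking $\Gr_{V_j}^{\alpha_j-1}$ for $j\in I$ and $V_j^0$ for $j\notin I$. Write $z_I=\prod_{j\in I}z_j$. By (\ref{eq:M}), the residue map $dz_I\otimes x\mapsto z_Ix$ is a canonical isomorphism from $\det N^*_{D_I}\otimes\cM_{I,\alpha}$ onto the $\alpha$-summand of $\cE_I$. We claim that it carries the induced Hodge filtration to $F^p\cE_I$.

Let $x\in F^p\cM$ represent a section of $\cM_{I,\alpha}$. Then $z_Ix=z^\alpha z^N\tilde s(w)$ for a holomorphic section $\tilde s$ of $\tF^p$. The residue is $\prod_{j\notin I}z_j^{-S_j}\,\tilde s|_{w_I=0}$, so it lies in $F^p\cE_I$.

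Conversely, take a section of the $\alpha$-summand of $F^p\cE_I$. By (\ref{eq:strict}), it equals $\prod_{j\notin I}z_j^{-S_j}\,N_\alpha\tilde s|_{w_I=0}$ for a holomorphic section $\tilde s$ of $\tF^{p+|I_\alpha|}$. After averaging, we may assume that $s=z^\alpha z^N\tilde s$ is single-valued. By (a), the section
$$x=\Big(\prod_{j\in I_\alpha}\partial_j\Big)\big(z_{I\setminus I_\alpha}^{-1}\,s\big)$$
lies in $F^p\cM$, and its residue is the given section. This proves the claim, and with it the independence of coordinates.

Substituting the graded pieces in (\ref{eq:lambdaK}) gives the formula, because $\Gr^p_F\cK^q$ involves $\Gr_F^{p-q}\cE_I$.
\end{proof}

\subsection{Polarizations on the images of the residues}

\begin{propo}\label{prop:pol}
Over every compact subset of $D_I$, we have
$$[E_I,h_I]=\sum_p(-1)^p[\Gr^p_F\cE_I]$$
in topological $K$-theory.
\end{propo}

\begin{proof}
Let $h_I'$ be the orthogonal sum of the forms $h_I'(N_\alpha a,N_\alpha b)=h(N_\alpha a,b)$ on the $\alpha$-summands of $E_I$. On such a summand,
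$$h_I(x,y)=h_I'(C_1^{-1}x,y),\qquad C_\kappa=\prod_{j\in I\setminus I_\alpha}(1-\kappa+\kappa R_j).$$
The operator $C_\kappa$ is self-adjoint and invertible for $0\le\kappa\le1$. Hence $[E_I,h_I]=[E_I,h_I']$. It now suffices to find a continuous isomorphism $\cE_I\to E_I$ over the compact set that takes $F$ to a filtration polarized by $h_I'$.

\smallskip
\textsc{An auxiliary variation}. We work in a polydisc as in Section \ref{sub:local}. A filtration $F$ of $\Psi$ defines a \emph{nilpotent orbit} if $N_jF^p\subset F^{p-1}$ for all $j$, and $t^NF$ is polarized for all small $t_1,\dots,t_l>0$. The filtration $\tF(0)$ defines one \cite{Sc}. The descent lemma (\cite[1.16]{CKS}, \cite[2.1.5]{KK}) says that a nilpotent orbit induces one on $N_j\Psi$, with filtration $N_jF^{p+1}$ and form $(N_ja,N_jb)\mapsto h(N_ja,b)$.

The sign of this form in our conventions can be read off from a Jordan block of size two, generated by $a\in F^{p+1}$. There $h(t^Na,t^Na)=h(a,a)+2\log t\,h(Na,a)$ has sign $(-1)^{p+1}$ for small $t$. So $h(Na,a)$ has sign $(-1)^p$, as required.

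Apply the descent lemma for each $j\in I_\alpha$, and take the $\alpha$-summand. By (\ref{eq:strict}), we find that $\tF_I(0)$ defines a nilpotent orbit for $h_I'$. Extend $\tF_I$ to the polydisc independently of $w_I$. The family $z^N\tF_I(w)$ is horizontal, again by (\ref{eq:strict}). By \cite[Theorem 2.8]{CK}, a horizontal family of this form whose limit is a nilpotent orbit is polarized near the origin. After shrinking the polydisc, we conclude that
$$|z|^N\tF_I(w)\quad\text{is polarized by }h_I'\text{ whenever }z_1\cdots z_l\ne0,$$
since $(z/|z|)^N$ is unitary. Period maps are distance decreasing \cite{Sc}. So the Hodge norm of this filtration and a fixed norm bound each other up to a constant times a power of $\max_j|\log|z_j||$.

\smallskip
\textsc{Truncation}. Let $\sigma_j$ be the norm of the canonical section of $\cO(D_j)$ for a smooth metric. For small $\epsilon>0$, the automorphism
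$$\prod_j\max(1,\epsilon/\sigma_j)^{R_j}$$
is defined off $D$ near our compact set. It extends to a continuous isomorphism $\cE\to E$ that takes $\cE_I$ to $E_I$. Indeed, in the frames $z^R\Psi$ and $(z/|z|)^R\Psi$ it is $t^R$, where
$$t_j=\max(|z_j|,\ \epsilon|z_j|/\sigma_j)$$
is continuous and bounded below by a positive multiple of $\epsilon$. The compact set is covered by finitely many polydiscs. So we need only show that, in each of them, $t^RF$ is polarized for all small $\epsilon$.

Suppose first that $z\in D_I$ lies on no other $D_j$. Up to a unitary transformation, the filtration $t^RF$ at $z$ is spanned by the vectors
$$t^N(t/|z|)^{S-\beta}g(w),$$
where $g$ runs through the adapted frame. Call $j\le l$ \emph{truncated} if $t_j\ne|z_j|$; in that case $|z_j|<t_j=O(\epsilon)$. Put $w_j'=t_j^{1/\mu}$ for truncated $j$, and $w_j'=w_j$ otherwise.

By (\ref{eq:exponents}), the factor $(t/|z|)^{S-\beta}$ does not change the terms of $g(w)$ that contain no truncated variable. It turns every other term into one whose norm is at most that of the corresponding term of $g(w')$. Hence, uniformly on a smaller polydisc,
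$$(t/|z|)^{S-\beta}g(w)=g(w')+O(\epsilon^{1/\mu}).$$
The filtration $t^N\tF_I(w')$ is polarized. The operators $t^{\pm N}$ and the distortion of its Hodge norm are bounded by a power of $|\log\epsilon|$. So, up to a unitary transformation, $t^RF$ is the image of this filtration under an automorphism whose distance from the identity, in the Hodge norm, is $O(\epsilon^{1/\mu}|\log\epsilon|^k)$ for some $k$.

Polarized filtrations form an open set on which the unitary group acts transitively, compatibly with Hodge norms. Therefore, for each sufficiently small $\epsilon$, the filtrations $t^RF$ stay in a compact set of polarized filtrations. By continuity they are also polarized at the remaining points of $D_I$.
\end{proof}

\begin{coro}\label{cor:NC}
In the situation of this section, $IT_{1,*}(Y;\V)=L_*(Y;\V,h)$.
\end{coro}

\begin{proof}
A rational cohomology class is determined by its restrictions to compact subsets. Propositions \ref{prop:G0} and \ref{prop:pol}, together with (\ref{eq:toddL}), therefore identify $IT_{1,*}(Y;\V)$ with the right-hand side in Corollary \ref{cor:L}.
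\end{proof}

\section{Proof of Theorem \ref{teo:main}}

\subsection{Projective direct images}
The next lemma is the analytic, Hermitian form of the computation behind \cite[Theorem 3]{FPS}; see also \cite[Section 4]{FP}.

\begin{lem}\label{lem:push}
Let $(Y,\V,h)$ be as in Section \ref{sec:hodge}, let $\cM$ be the Hodge module that extends $\V$, and let $\pi\colon Y\to X$ be projective. Decompose $\cP^{-2a}$ by strict supports $Z$, and let $\W_{Z,a}$ be the generic variation on $Z$. Then these variations have polarizations, with Hermitian forms $h_{Z,a}$, such that
\begin{align*}
\pi_*IT_{1,*}(Y;\V)&=\sum_{Z,a}(-1)^{n-\dim Z}\,IT_{1,*}(Z;\W_{Z,a}),\\
\pi_*L_*(Y;\V,h)&=\sum_{Z,a}(-1)^{n-\dim Z}\,L_*(Z;\W_{Z,a},h_{Z,a}).
\end{align*}
Both sums are locally finite. Over an open set where $\pi$ is an isomorphism, $(\W_{Z,0},h_{Z,0})$ is $(\V,h)$.
\end{lem}

\begin{proof}
The functor $\Gr_F\DR$ commutes with proper direct images \cite[2.3.7]{Sa1}. By strictness,
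$$\pi_*\lambda(\cM)=\sum_k(-1)^k\lambda(\cH^k\pi_*\cM).$$
In the Lefschetz decomposition, $\cP^{-k}$ contributes $(-1)^k\sum_{j=0}^k\lambda(\cP^{-k}(-j))$. This is $\lambda(\cP^{-k})$ for even $k$ and zero for odd $k$. The first formula follows.

For the second, use (L1) and (L2) to replace $R\pi_*IC_Y(\V)$ by its middle perverse cohomology. This is the orthogonal sum of the complexes $\ell^aIC_Z(\W_{Z,a})[-s]$, where $s=n-\dim Z$. Let $b_{Z,a}$ be the form induced on $\W_{Z,a}$. By (L3),
$$\pi_*L_*(Y;\V,h)=\sum_{Z,a}L_*(Z;\W_{Z,a},i^{s^2}b_{Z,a}).$$
By Theorem \ref{teo:saito}, $i^{s^2}b_{Z,a}$ is the Hermitian form of a polarization, up to a sign that depends only on $n$, $s$, $a$ and the weight of $\V$. We must show that this sign is $(-1)^s$.

We may assume that $k=s-2a\ge0$, since $\W_{Z,a}$ is generically a summand of $R^k\pi_*IC_Y(\V)$. It then suffices to compute the sign in one example. Take the projection $Z\times A\to Z$, where $Z$ is a ball, $A$ is an abelian variety of dimension $s$, and $\V$ is constant. For a non-zero primitive class $\omega\in H^{p,q}(A)$ with $p+q=k$, the Hodge-Riemann relations say that
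$$i^{k^2}\int_A\ell^{2a}\,\omega\wedge\bar\omega$$
has sign $(-1)^q$. Now $i^{k^2}=i^{s^2}$ and $(-1)^q=(-1)^s(-1)^p$, so the sign is $(-1)^s$. We may thus take $h_{Z,a}=(-1)^si^{s^2}b_{Z,a}$.
\end{proof}

\subsection{End of the proof}
We prove the second equality of Theorem \ref{teo:main} for all spaces at once, by induction on $n=\dim X$. Let $U\subset X$ be the Zariski open set on which $\V$ is defined. Both classes commute with restriction to open sets. So it suffices to prove the equality on each relatively compact open set $X'\subset X$.

Apply Hironaka's theorem over a neighborhood of the closure of $X'$ (see \cite{Wl}). We obtain a projective morphism $\pi\colon Y\to X'$ from a manifold, which is an isomorphism over $U\cap X'$. The complement of $\pi^{-1}U$ is a finite union of smooth divisors with normal crossings, and $\pi^*\V$ satisfies the hypotheses of Section \ref{sec:hodge}.

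By Corollary \ref{cor:NC}, the left-hand sides of the two formulas in Lemma \ref{lem:push} are equal. On the right-hand sides, the terms with $\dim Z=n$ add up to $IT_{1,*}(X';\V)$ and to $L_*(X';\V,h)$, respectively. The remaining terms are absent if $n=0$, and otherwise they agree by induction. This proves Theorem \ref{teo:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
On a rational homology manifold, $\Q_X[n]$ is the perverse intersection complex. The constant Hodge module is then $IC_X^H[-n]$, which gives (i). For (ii), push the equality of Theorem \ref{teo:main} forward to a point, and use $\lambda(X;\Q)=\sum_p[I\Omega^p_X]$.
\end{proof}

\end{document}
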